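\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\gl}{\mathrm{gl}\,}
\newcommand{\fil}{\mathrm{fill}\,}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ps}{\mathsf{p}}

\title{\bf Open-closed conformal field theories\\ from critical loop models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct the critical $O(n)$ loop model as an open-closed conformal field theory on surfaces of every genus, for each coupling constant $g\in(0,3/2)$ that is neither rational nor a Liouville number. The amplitudes satisfy Segal's sewing axioms along arcs and along closed curves. The closed sector is obtained from the open sector by writing the vacuum exactly as an average of holes. We derive the torus partition function of di Francesco, Saleur and Zuber. We also extend Pasquier's height models beyond Dynkin diagrams, obtaining Segal theories with discrete spectrum and transcendental central charge.
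\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

An open-closed conformal field theory assigns amplitudes to Riemann surfaces with or without boundary, compatibly with sewing along arcs and closed curves \cite{S}. Kong \cite{K} described the disk and sphere part of this structure by open-closed field algebras. He constructed them over vertex operator algebras with finitely many irreducible modules. In that setting the closed sector can be recovered from the open sector \cite{FRS,KR}, a strategy also used for logarithmic theories \cite{GR}. Without finiteness conditions there are few interacting examples. The main ones are Liouville theory \cite{GKRV}, whose spectrum is continuous, and its compactified imaginary version \cite{GKR}, whose central charge is rational.

The critical $O(n)$ loop model is the basic candidate for an irrational theory with discrete spectrum. Its torus and annulus partition functions were predicted in \cite{DSZ} and \cite{C}. Numerical bootstrap results indicate that its correlation functions are indexed by combinatorial maps \cite{GJNRS}. Recent work based on conformal loop ensembles treats three-point functions \cite{ACJ}, two-point functions on the disk \cite{JSW}, and four-point functions on the sphere \cite{CLE1,CLE2}. Roux, Jacobsen and Saleur \cite{RJS} note that a construction satisfying Segal's axioms is still missing. We give one here.

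\begin{ass}\label{ass}
Throughout, $0<g<3/2$, and there is a constant $C$ with $\mathrm{dist}(mg,\Z)\ge C^{-1}m^{-C}$ for all $m\ge1$. Almost every $g$ has this property. We put
\[
n=-2\cos\pi g,\quad \kappa=\frac4g,\quad c=1-\frac{6(1-g)^2}{g},\quad
h_{r,s}=\frac{(gr-s)^2-(1-g)^2}{4g}.
\]
\end{ass}

The amplitude of a surface $S$ will lie in a space $\Sk(S)$ of rapidly convergent sums $\sum_\gamma Z_\gamma\gamma$ over isotopy classes of multicurves.

\begin{thm}\label{A}
There are amplitudes $Z(S)\in\Sk(S)$, for surfaces $S$ of any genus with or without boundary, with the following properties.
\begin{enumerate}
\item They are invariant under isometries and Weyl covariant with central charge $c$.
\item On disks they are given by the conformal blocks of the irreducible Virasoro modules of weights $h_{k+1,1}$, $k\in\N$.
\item They satisfy the sewing identity \eqref{opensew} along every arc and the sewing identity \eqref{closedsew} along every closed curve. Both converge absolutely.
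\item Let $\#\gamma$ be the number of components of $\gamma$. On the flat torus $\C/(\Z+\tau\Z)$, with $y=\mathrm{Im}\,\tau$, we have for all $\vartheta\in\C$
\begin{equation}\label{torus}
\sum_\gamma Z_\gamma(2\cos\vartheta)^{\#\gamma}
=\frac{\sqrt{g/y}}{2|\eta(\tau)|^2}\sum_{m,m'\in\Z}
e^{-\pi g|m+m'\tau|^2/4y}\cos\big(\vartheta\gcd(m,m')\big).
\end{equation}
\end{enumerate}
\end{thm}

From these amplitudes we obtain state spaces, the bulk fields $V_{(r,s)}$, and their correlation functions in every genus (Corollary \ref{fields}). Evaluating multicurves by the state sum of a graph gives conformal field theories with ordinary numerical amplitudes. For Dynkin diagrams this state sum is due to Pasquier \cite{P}.

\begin{thm}\label{B}
Let $\Gamma$ be a finite connected simple graph and let $g\in(0,3/2)$ be irrational. Suppose that the adjacency matrix of $\Gamma$ has a nowhere vanishing eigenvector with eigenvalue $-2\cos\pi g$. Then there is an open-closed conformal field theory, defined in all genera, whose boundary conditions are the vertices of $\Gamma$ and in which bordisms act by trace class operators on a Hilbert space. Its torus partition function is the sum of \eqref{torus} over the eigenvalues $2\cos\vartheta$ of $\Gamma$. Its central charge is transcendental, and its holomorphic fields form exactly the Virasoro vertex operator algebra.
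\end{thm}

The proof has two main steps. The first is to show that open sewing converges, although there is no unitarity and there are infinitely many modules. We do this by estimates in Fock space. The second is to remove the last hole from a surface. The estimates of the first step degenerate as a hole shrinks, so one cannot simply pass to the limit. We use the level two null vector to show that a small hole is an average of holes of fixed size. The vacuum is then such an average too, and every closed sewing becomes an integral of open sewings.

Several ingredients come from earlier work. The disk theory rests on \cite{CJORY,KK,Ks}, and the screening integrals on \cite{DF}. The relation between screening operators and Jack polynomials is from \cite{MY,TW}, and the expansion over Kac poles follows an idea of Zamolodchikov \cite{Z}. The passage from null vectors to martingales is from \cite{BB}. The diffusion we use is the one behind the exploration of conformal loop ensembles \cite{Sh,SSW}. Closing holes in rational theories is studied in \cite{BR}, and generating functions over multicurves appear for $n=2$ in \cite{Du}.

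We do not treat rational $g$, and we make no claim about limits of lattice models. The inner product in Theorem \ref{B} is auxiliary; the theories are not unitary. Closed sewing is proved in Segal's form, as composition and trace of operators. We do not prove that it can be rewritten as a convergent sum over eigenvectors, as the axioms of \cite{K} would require.

Section 1 constructs the amplitudes of surfaces with boundary. Section 2 closes the holes and proves interior sewing. Section 3 gives the operator formulation, computes the torus amplitude and treats height models.

Convention of notations: $\N=\{0,1,\dots\}$, $\D$ is the open unit disk and $\hat\C$ is the Riemann sphere. The Virasoro generators are $L(m)$. We write $M_k$ for the irreducible module of weight $h_k=h_{k+1,1}=k(k+2)g/4-k/2$, $v_k$ for its highest weight vector, and $\psi=v_1$. The letters $C,\delta$ denote positive constants that may change from line to line.

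\section{The open sector}

\subsection{Surfaces and multicurves}

A \emph{surface} is a compact oriented Riemannian surface whose metric extends smoothly to the double, with finitely many punctures on the boundary. Each puncture has an analytic local coordinate with values in the upper half-plane, a label $k\in\N$, and a vector in $M_k$. Amplitudes are linear in these vectors and multiplicative under disjoint union.

A \emph{multicurve} is a compact one-dimensional submanifold with $k$ endpoints next to each puncture of label $k$, and no other endpoints. It is taken up to isotopy, and a contractible loop is replaced by the factor $n$. Let $|\gamma|$ be the number of endpoints of $\gamma$ plus its minimal length.

\begin{defn}
$\Sk(S)$ is the Fr\'echet space of sums $\sum Z_\gamma\gamma$, over multicurves without contractible loops, such that $\sum|Z_\gamma|C^{|\gamma|}<\infty$ for every $C$.
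\end{defn}

Gluing boundary intervals or circles, and filling a boundary circle with a disk, induce continuous maps on these spaces. We denote them by gl and fill.

\emph{Weyl covariance} means that multiplying the metric by $e^{2\sigma}$ multiplies $Z(S)$ by
\begin{equation}\label{weyl}
\exp\Big(\frac c{24\pi}\int_S(|\nabla\sigma|^2+2K\sigma)\,dA\Big),
\end{equation}
where $K$ is the curvature. The \emph{Ward identities} are the following two standard properties \cite{Ga,H}.
\begin{itemize}
\item[(W1)] One can insert stress tensors $T(z)$ at points of the double. The result is meromorphic, obeys the Virasoro operator product expansion and the Schwarzian transformation rule, and has the expansion $\sum_m z^{-m-2}Z(S;\dots,L(m)u,\dots)$ at a puncture carrying $u$.
\item[(W2)] Under a variation of the metric away from the punctures, the derivative of $Z$ is the integral of the insertion of $T$ against the Beltrami differential, plus $Z$ times a universal local integral. In particular, regluing along a circle by a holomorphic vector field $v$ inserts $\frac1{2\pi i}\oint vT$, its mirror image, and a local scalar.
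\end{itemize}

\subsection{Disks}

By \cite{CJORY,KK,Ks}, the $M_k$ are the simple objects of a semisimple tensor category with the fusion rules of $\mathfrak{sl}_2$, in which products and iterates of intertwining operators converge and are associative. It is the Temperley--Lieb category with loop weight $n$. The generator is $M_1$, and $M_k$ is the image of the Jones--Wenzl projector $\pi_k$. Its dimension is
\[
d_k=\sin((k+1)\vartheta_0)/\sin\vartheta_0,\qquad \vartheta_0=\pi(1-g).
\]
We normalize the cap by $\langle\psi(x)\psi(y)\rangle=|x-y|^{-2h_1}$.

Thus, for a punctured half-plane, each planar pairing $D$ of the endpoints gives a conformal block $B_D$. These blocks are also covariant under a M\"obius map that carries a puncture past $\infty$. It suffices to check this when all vectors are $\psi$, and it is clear for two punctures. With more punctures, $D$ pairs two points that are adjacent in both charts. Their operator product expansion then reduces the claim to fewer punctures.

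For the round hemisphere, define $Z$ to be the unique element of $\Sk$ that is fixed by the projectors at the punctures and satisfies
\[
\sum_\gamma Z_\gamma\, n^{\#(\gamma\cup D)}=B_D\qquad\text{for all }D .
\]
Extend it to other metrics by \eqref{weyl}. It satisfies the Ward identities. For $2m$ insertions of $\psi$, the functions $n^mZ_\gamma$ are the pure partition functions of multiple $\mathrm{SLE}_\kappa$ \cite{KP}.

Let $Y_{ab}^k$, where $k=a+b-2l$, be the intertwining operator of the diagram with $l$ arcs between $M_a$ and $M_b$. Let $\beta(a,b,l)$ be its coefficient on highest weight vectors. We normalize the $v_k$ by $\beta(a,b,0)=1$. This is consistent, because the blocks without arcs are products of powers of coordinate differences. Let $\langle\,,\rangle_k$ be the invariant form on $M_k$ given by $Y_{kk}^0$, with coordinates $z$ and $-1/z$. Define by analytic continuation in $a,b$
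\[
I(a,b,l)=\int_{0<w_1<\dots<w_l<1}\prod_i w_i^{-ag}(1-w_i)^{-bg}\prod_{i<j}(w_j-w_i)^{2g}\,dw .
\]

\begin{lemma}\label{beta}
We have $|\beta(a,b,l)/I(a,b,l)|\le C^l$ and $|\beta(k,k,k)|^{-1}\le e^{Ck\log(k+2)}$.
\end{lemma}
\begin{proof}
Detach the last of the $a$ strands, and put $v_{a-1},\psi,v_b$ at $0,x,1$. The highest weight coefficient solves a hypergeometric equation with exponent differences $ag-1$, $(b+1)g-1$, $(k+1)g-1$. At $x=1$ it has only the exponent of $M_{b-1}$, with coefficient $\beta(1,b,1)\beta(a-1,b-1,l-1)$. At $x=0$ the exponent of $M_a$ has coefficient $\beta(a,b,l)$. Gauss's connection formula gives
\[
\frac{\beta(a,b,l)}{\beta(1,b,1)\beta(a-1,b-1,l-1)}
=\frac{\Gamma(2-(b+1)g)\,\Gamma(1-ag)}{\Gamma(1-lg)\,\Gamma(2-(a+b-l+1)g)} .
\]
The case $b=l=1$ and its mirror image determine $\beta(1,b,1)$. Hence
\[
\beta(a,b,l)=\prod_{i=0}^{l-1}\frac{\Gamma(2-2g)\,\Gamma(1-(a-i)g)\,\Gamma(1-(b-i)g)}
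{\Gamma(1-g)\,\Gamma(1-(i+1)g)\,\Gamma(2-(a+b-l+1-i)g)} .
\]
By Selberg's formula and the reflection formula, $\beta/I=\mathrm{const}^l\prod_{j\le l}\sin\pi jg$. For $a=b=l=k$ the product telescopes to
\[
\mathrm{const}^k\,\frac{\Gamma(1-g)}{\Gamma(1-(k+1)g)}\prod_{j=1}^k(1-(j+1)g)^{-1}.
\]
Assumption \ref{ass} now gives the second bound.
\end{proof}

\subsection{Estimates in Fock space}

Put $\alpha=\sqrt{2g}$, $\alpha'=-\sqrt{2/g}$ and $2\alpha_0=\alpha+\alpha'$. Let $F_p$ be the Fock module of $[J_m,J_{m'}]=m\delta_{m+m',0}$ with $J_0=p$. Give it the Hermitian norm for which $J_m^*=J_{-m}$, and the Virasoro action
\[
L(m)=\tfrac12\sum_j{:}J_{m-j}J_j{:}-(m+1)\alpha_0J_m .
\]
Its contragredient is $F_{2\alpha_0-p}$. Write $F_{r,s}$ for $p=\alpha_0-(r\alpha+s\alpha')/2$.

We use the following facts, valid for irrational $g$ and $r,s\ge1$ \cite{IK}. The module $F_{-r,-s}$ is a Verma module. The highest weight vector of $F_{r,s}$ generates an irreducible submodule, and the quotient is irreducible of weight $h_{r,s}+rs$. In particular $M_k\subset F_{k+1,1}=F_{-k\alpha/2}$. We give $M_k$ the induced norm.

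\begin{defn}
A family of tensors is \emph{tempered} if, for every $\varepsilon>0$, its component with labels $k_i$ and levels $N_i$ has norm at most $C_\varepsilon\exp(\varepsilon\sum_i(k_i^2+N_i))$.
\end{defn}

Level $N$ has dimension $e^{O(\sqrt N)}$, so the choice of tensor norm does not matter. The \emph{generating function} of a tensor is its value on the coherent vectors $\exp(\sum_m\xi_mJ_{-m}/\sqrt m)|p\rangle$, with $\xi$ finitely supported.

\begin{lemma}\label{cauchy}
If a generating function is bounded by $B\exp(\frac12|\xi|^2+C|\xi|)$, then the component of total level $N$ has norm at most $B\exp(C'\sqrt N\log(N+2))$.
\end{lemma}
\begin{proof}
Consider the orthonormal basis vector with occupation numbers $t_m$, and apply Cauchy's estimate on the torus $|\xi_m|^2=t_m$. This gives the bound
\[
Be^{C\sqrt N}\prod_m\big(t_m!\,e^{t_m}t_m^{-t_m}\big)^{1/2}.
\]
Only $O(\sqrt N)$ of the $t_m$ are nonzero, and each contributes a factor $O(N^{1/4})$.
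\end{proof}

\begin{prop}\label{vertex}
Suppose that the closed unit coordinate disks at three punctures are embedded and disjoint in the double of a disk. Then the three-point blocks are tempered, locally uniformly in the geometry.
\end{prop}
\begin{proof}
We may assume that the inverse coordinates $f_1,f_2,f_3$ take values in $\C$, and that the real interval between the first two disks is finite.

\emph{Step 1: free field correlators.} Insert Fock modules with real charges $p_i$ at the punctures. Insert vertex operators of charge $\alpha$ at points $w_1,\dots,w_l$ of a fixed compact set outside the disks. Assume that the total charge is $2\alpha_0$.

Let $\rho_i$ be the real trigonometric density on the unit circle with mass $p_i$ and moments $\int z^m\rho_i=\sqrt m\,\xi_{i,m}$. Then $-\iint\log|z-z'|\rho_i\rho_i=|\xi_i|^2$. A vertex operator of charge $p$ is primary of weight $p^2/2-\alpha_0p$. The coordinate change $f_i$ therefore transports the charge distribution $\rho_i$ and multiplies the coherent vector by
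\[
\exp\Big(\frac12\iint\log\frac{f_i(z)-f_i(z')}{z-z'}\,\rho_i\rho_i-\alpha_0\int\log f_i'\;\rho_i\Big).
\]
Put $\mu=\sum_if_{i*}\rho_i+\alpha\sum_j\delta_{w_j}$. By Wick's formula, the generating function $G$ satisfies
\[
\log|G|=\frac12\iint\log|z-z'|\,d\mu\,d\mu+\frac12|\xi|^2-\alpha_0\sum_i\int\log|f_i'|\,\rho_i ,
\]
where the self-interactions of the point charges are omitted.

Spread each point charge uniformly over a small circle of fixed radius. This leaves its interaction with the $\rho_i$ unchanged. By subharmonicity it can only increase the mutual terms of the point charges, and the new self-interactions total $O(l)$. A signed measure of mass $2\alpha_0$ and finite energy, supported in a disk of radius $R$, satisfies $\iint\log|z-z'|\le4\alpha_0^2\log R$, by positivity of logarithmic energy. Hence
\begin{equation}\label{coulomb}
|G|\le\exp\Big(\tfrac12|\xi|^2+C\big(1+l+|\xi|+\textstyle\sum_i|p_i|\big)\Big).
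\end{equation}

\emph{Step 2: contours.} Integrate the $w_j$, in increasing order, from the first puncture to the second. For large $p_1,p_2$ there are no boundary terms, so this gives an intertwining operator. Continue it to $p_1=-a\alpha/2$ and $p_2=-b\alpha/2$. By the fusion rules, its restriction to $M_a\otimes M_b$ takes values in $M_k$ and equals $(I/\beta)Y_{ab}^k$.

We move the contours away from the punctures. Let $\phi$ be symmetric, holomorphic on $\D^j$ and continuous on its closure. Let $I_t$ be the integral of $\phi\prod z_i^A\prod(z_i-z_{i'})^{2g}$ with $t$ ordered variables on the unit circle and $j-t$ ordered variables on $(0,1)$. Moving one variable around the boundary of the slit disk gives, up to a phase,
\[
\sin(\pi(t+1)g)\,I_{t+1}=2\sin(\pi(j-t)g)\,\sin\pi(A+(j-t-1)g)\,I_t .
\]
So $I_0=I_j/\prod_{i=0}^{j-1}2\sin\pi(A+ig)$ up to a phase, and this continues analytically in $A$.

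Apply this in slightly enlarged coordinate disks, with $A\equiv-ag$ and $A\equiv-bg$ modulo $\Z$. The operator becomes a sum of at most $(l+1)^2$ integrals over two circles and the segment between them. Since $j\le l\le\min(a,b)$, no sine vanishes. By Assumption \ref{ass}, the coefficients are $e^{O(l\log(a+b+2))}$. Now \eqref{coulomb} and Lemmas \ref{beta} and \ref{cauchy} show that $Y_{ab}^k$ is tempered, as a form on $M_a\otimes M_b\otimes M_k^*$ in the given coordinates.

\emph{Step 3: the invariant form.} Take output label $0$, with the first two disks equal to $|z|\le e^{-\varepsilon}$ and $|z|\ge e^\varepsilon$. Since $\varepsilon$ is arbitrary, the forms $\langle\,,\rangle_k$ are tempered. Using them to identify $M_k$ with $M_k^*$ completes the proof.
\end{proof}

\subsection{The inverse of the invariant form}

Sewing also involves the inverse of $\langle\,,\rangle_k$, which would need a negative number of screening charges. We estimate it by partial fractions.

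\begin{prop}\label{inverse}
The inverses of the forms $\langle\,,\rangle_k$ are tempered.
\end{prop}
\begin{proof}
Let $\E_r$ denote expectation on $(S^1)^r$ with density proportional to $\prod_{i<j}|w_i-w_j|^{2g}$. Let $\ps_m$ be the power sums, and $P_\lambda,Q_\lambda$ the dual Jack bases with parameter $1/g$. By \cite[VI.10]{M},
\begin{gather*}
\sum_\lambda P_\lambda(w)Q_\lambda(y)=\exp\Big(g\sum_m\frac{\ps_m(w)\ps_m(y)}m\Big),\qquad
\E_r[P_\lambda(w)Q_\mu(\bar w)]=\delta_{\lambda\mu}\mathcal N_\lambda(r),\\
\mathcal N_\lambda(x)=\prod_{(i,j)\in\lambda}\frac{x-i+1+(j-1)/g}{x-i+j/g}.
\end{gather*}
For $r\ge1$ and $s\in\Z$, the screening operator
\[
\Sigma_{r,s}=\E_r\Big[\prod_iw_i^s\,\exp\Big(\alpha\sum_m\frac{J_{-m}\ps_m(w)}m\Big)
\exp\Big(-\alpha\sum_m\frac{J_m\ps_m(\bar w)}m\Big)\Big]
\]
is a Virasoro map $F_{r,s}\to F_{-r,s}$ \cite{IK,TW}. For $s\ge1$, replacing $(g,\alpha,r,s)$ by $(1/g,\alpha',s,-r)$ gives $\Sigma'_{r,s}:F_{-r,s}\to F_{-r,-s}$.

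\emph{Step 1: these operators are tempered uniformly in $r,s$.} If $\lambda$ has at most $r$ rows, each factor of $\mathcal N_\lambda(r)$ is $1+O(1/(r-i+j))$. The pairs $(r-i,j)$ are distinct points of a quadrant. Hence
\[
0\le\mathcal N_\lambda(r)\le e^{C\sqrt{|\lambda|}}\le C_\varepsilon e^{\varepsilon|\lambda|}.
\]
For other $\lambda$ we have $\mathcal N_\lambda(r)=0$. Between coherent vectors $\xi$ and $\zeta$, the matrix element of $\Sigma_{r,s}$ has modulus at most
\[
e^{\mathrm{Re}\langle\zeta,\xi\rangle}\,
\E_r\Big|\exp\sum_m\frac{\alpha(\bar\zeta_m-\bar\xi_m)\ps_m(w)}{2\sqrt m}\Big|^2
\le C_\varepsilon\exp\Big(\mathrm{Re}\langle\zeta,\xi\rangle+\frac12\sum_me^{\varepsilon m}|\zeta_m-\xi_m|^2\Big).
\]
Here we expanded in Jack polynomials. Since $2e^{\varepsilon m}-1\le e^{2\varepsilon m}$, the exponent is at most $\frac12\sum e^{2\varepsilon m}(|\zeta_m|^2+|\xi_m|^2)$. So Lemma \ref{cauchy} applies to $e^{-\varepsilon N}\Sigma_{r,s}e^{-\varepsilon N}$, where $N$ is the level. The same proof works for $\Sigma'_{r,s}$.

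\emph{Step 2: the reflection operator.} Let $R(x):F_{\alpha_0-x\alpha/2}\to F_{\alpha_0+x\alpha/2}$ be the Virasoro map that preserves the highest weight vector. At each level it is rational in $x$. For positive integers $r$ we have $R(r)=\Sigma_{r,0}$. Therefore, for all $x$,
\[
R(x)=\sum_\lambda\mathcal N_\lambda(x)\,Q_\lambda(y_-)P_\lambda(y_+),\qquad
\ps_m(y_\mp)=\pm\alpha J_{\mp m}/g .
\]
Its poles are simple. At level $N$ they lie at $x=r-s/g$ with $r,s\ge1$ and $rs\le N$. Moreover $R(\infty)={:}\exp(-2\sum J_{-m}J_m/m){:}$ is the isometry induced by $J\mapsto-J$.

\emph{Step 3: residues.} Let $\rho=(s^r)$, and let $c_{r,s}$ be the residue of $\mathcal N_\rho$ at $r-s/g$. The residue of $R$ there is a Virasoro map $F_{r,s}\to F_{-r,-s}$. It vanishes below level $rs$, and at level $rs$ it equals $c_{r,s}Q_\rho(y_-)P_\rho(y_+)$.

In $r$ variables, $P_\rho(w)=\prod w_i^s$. So $\Sigma_{r,s}=\mathcal N_\rho(r)P_\rho(y_+)$ at level $rs$. Likewise, by Jack duality, $\Sigma'_{r,s}$ sends the highest weight vector to $(-1)^{rs}\mathcal N'Q_\rho(y_-)$, where $\mathcal N'$ is $\mathcal N_{(r^s)}(s)$ with $g$ inverted. Reindexing the product shows that $\mathcal N'=\mathcal N_\rho(r)^{-1}$. Since $F_{r,s}$ is generated by levels $0$ and $rs$, we conclude that
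\begin{equation}\label{fractions}
R(x)=R(\infty)+\sum_{r,s\ge1}\frac{(-1)^{rs}c_{r,s}}{x-r+s/g}\,\Sigma'_{r,s}\Sigma_{r,s}.
\end{equation}
The product defining $c_{r,s}$ telescopes. Using $\log(1+t)\le\sqrt t$, we get
\[
|c_{r,s}|=\Big|r-\frac sg\Big|\prod_{v=1}^{s-1}\Big|1-\frac{rg}v\Big|\prod_{u=1}^{r-1}\Big|1-\frac s{gu}\Big|\le e^{C\sqrt{rs}} .
\]

\emph{Step 4: conclusion.} At $x=1/g-k-1$, the map $R(x)$ goes from the Verma module $F_{k+1,1}^*$ onto $M_k\subset F_{k+1,1}$. Up to a sign at each level, it is $\beta(k,k,k)$ times the inverse of $\langle\,,\rangle_k$. By Assumption \ref{ass}, the denominators in \eqref{fractions} that occur at level $N$ are at least $C^{-1}(k+N+1)^{-C}$ in modulus. Steps 1 and 3 and Lemma \ref{beta} give the result.
\end{proof}

\subsection{Boundary sewing}

Suppose that two punctures of $S'$ have coordinates $z,z'$ covering disjoint neighborhoods of closed unit half-disks, on which the metric is round. Removing the half-disks and setting $zz'=-1$ gives a surface $S$. Conversely, $S$ can be cut in this way along any arc joining boundary points, after a small isotopy of the arc and a conformal change of metric.

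\begin{prop}\label{open}
The disk amplitudes extend uniquely to Weyl covariant amplitudes, on surfaces all of whose components have boundary, such that
\begin{equation}\label{opensew}
Z(S)=\sum_kd_k\sum_i\gl Z(S';u_i,u^i).
\end{equation}
Here $u_i,u^i$ are dual homogeneous bases of $M_k$. The Ward identities hold. If the closed unit half-disks at the punctures are embedded and disjoint, then on unit vectors of labels $k_i$ and levels $N_i$ each seminorm of $Z(S)$ is at most
\begin{equation}\label{decay}
C\exp\Big(-\delta\sum_i(k_i^2+N_i)\Big),
\end{equation}
locally uniformly in the geometry.
\end{prop}
\begin{proof}
Cut $S$ into disks with three punctures, adding vacuum punctures if necessary. Define $Z(S)$ by applying \eqref{opensew} at all cuts.

\emph{Convergence.} The amplitude of each piece is a three-point block times a trivalent vertex of projectors, divided by the corresponding theta network. A theta network with labels at most $k$ is a product of $O(k)$ factors $d_j^{\pm1}$ with $j=O(k)$. In terms of the Temperley--Lieb generators $e_j$, we also have \cite{FK}
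\[
\pi_k=(\pi_{k-1}\otimes1)\sum_{j=1}^k\pm\frac{d_{j-1}}{d_{k-1}}\,e_{k-1}\cdots e_j .
\]
By Assumption \ref{ass}, expanding into multicurves therefore costs a factor $e^{O(k\log k)}$. The multicurves that occur satisfy $|\gamma|\le C\sum k_i$.

Every coordinate half-disk can be enlarged slightly. This gains a factor $e^{-\delta(h_k+N)}$ at each puncture. Since $h_k\sim gk^2/4$, Propositions \ref{vertex} and \ref{inverse} give locally uniform convergence and the bound \eqref{decay}.

\emph{Ward identities.} On a piece, an insertion of $T(z)$ outside the coordinate disks is a sum of modes $L(m)$ acting at the punctures, with exponentially decreasing coefficients. These modes are polynomially bounded on Fock space. So the series with stress tensors inserted also converge. Their expansions on the two sides of a cut agree, because $\langle\,,\rangle_k$ is invariant. This gives (W1), and termwise differentiation gives (W2).

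\emph{Independence of the cuts.} First let $S$ be a disk. By (W1), the sewn series and the original amplitude both lie in the finite-dimensional space of conformal blocks. By (W2), they satisfy the same linear differential equation when the pieces are deformed. They agree when the pieces are nested by affine maps, since this is the associativity of intertwining operators. The configurations of pieces of a given combinatorial type form a connected set, so they agree everywhere.

For general $S$, it follows that adding an arc to a system that cuts $S$ into disks does not change the sum. Any two such systems are related by adding and removing arcs. For small isotopies, use parallel copies of the arcs. For different isotopy classes, use flips \cite{Ha}.
\end{proof}

\section{The closed sector}

In this section we represent the vacuum by holes. We then use this representation to define the amplitudes of closed surfaces and to prove interior sewing.

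\subsection{Holes}

A \emph{patch} on $S$ is a closed interior coordinate disk, identified with $\{1\le|z|\le\infty\}$. Let $f:\D\to\C$ be univalent, with $f(0)=0$ and $f'(0)\ge8$. By Koebe's theorem, $f(\D)$ contains $\{|z|<2\}$. Let $S_f$ be obtained by removing the \emph{hole} $\hat\C\setminus f(\D)$ from the patch and attaching the boundary circle $\partial\D$ through $f$.

The surface $S_f$ can be constructed by gluing along $1<|z|<2$. It therefore varies continuously under locally uniform convergence of $f$, however irregular the hole is. Give it any metric that agrees with that of $S$ outside the patch and near $|z|=1$. Completing the patch by a fixed disk $\{|z|\le1\}$ gives in the same way a sphere $\hat\C$ and a disk $\hat\C_f$. Let $Z_0(\hat\C)$ be a nonzero Weyl covariant scalar, whose normalization is fixed below.

For distinct $x,y\in\partial\D$, put
\[
\Phi_S(f,x,y)=Z_0(\hat\C)\,\frac{\fil Z(S_f;\psi(x),\psi(y))}{\fil Z(\hat\C_f;\psi(x),\psi(y))}\ \in\Sk(S).
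\]
Here fill closes the hole and joins $x$ to $y$ inside it. The denominator is a nonzero multiple of $|x-y|^{-2h_1}$. Since \eqref{weyl} is local, $\Phi_S$ does not depend on the auxiliary metrics and is Weyl covariant in $S$. Define $\Phi_S(f)$ in the same way without the two insertions.

\begin{lemma}\label{pde}
Uniformly for $f$ in compact sets,
\begin{equation}\label{diag}
\Phi_S(f,x,y)=\Phi_S(f)+O(|x-y|^2).
\end{equation}
Write $x=e^{iW}$, $y=e^{iV}$ and $\theta=V-W\in(0,2\pi)$. Let $\mathcal D$ be the derivative in the direction $\dot f(z)=-zf'(z)(x+z)/(x-z)$. Then
\begin{equation}\label{generator}
\Big(\frac\kappa2\partial_W^2+\frac{6-\kappa}2\cot\frac\theta2\,\partial_W+\cot\frac\theta2\,\partial_V+\mathcal D\Big)\Phi_S=0 .
\end{equation}
\end{lemma}
\begin{proof}
Cut along a small arc surrounding $x$ and $y$. Joining $x$ to $y$ kills the channel $M_2$. The remaining channel $M_0$ has no vector of weight one. This gives \eqref{diag}.

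The variation $\mathcal D$ reglues along a circle $|z|=r<1$ by the vector field $v=-z(x+z)/(x-z)$, which is its own mirror image. So the two contour integrals in (W2) bound the annulus $r<|z|<1/r$ in the double, and reduce to residues at $x$ and $y$. Use angular coordinates there, together with the null vector relation $2L(-2)\psi=\frac\kappa2L(-1)^2\psi$. We find that the numerator and the denominator are both annihilated by
\[
\frac\kappa2\partial_W^2+\cot\frac\theta2\,\partial_V-\frac{h_1}{2\sin^2(\theta/2)}+\mathcal D+\chi ,
\]
with the same local scalar $\chi$. The logarithmic $W$-derivative of the denominator is $h_1\cot(\theta/2)$, and $\kappa h_1=(6-\kappa)/2$. Taking the quotient gives \eqref{generator}.
\end{proof}

The space $X=\{(f,x,y):f'(0)=8,\ x,y\in\partial\D\}$ is compact and metrizable. By \eqref{diag}, $\Phi_S$ extends continuously to $X$.

\begin{prop}\label{inflate}
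For every $t>0$ there is a probability measure $\nu_t$ on $X$, independent of $S$, such that
\[
\Phi_S(8e^tz)=\int_X\Phi_S\,d\nu_t .
\]
\end{prop}
\begin{proof}
Fix a small $\varepsilon>0$. Start from $f_0(z)=8e^tz$ and $\theta=2\varepsilon$, and run the process with generator \eqref{generator}. Thus
\[
dW=\sqrt\kappa\,dB+\frac{6-\kappa}2\cot\frac\theta2\,ds,\qquad dV=\cot\frac\theta2\,ds,
\]
where $B$ is a Brownian motion, and $f_s$ follows the radial Loewner equation driven by $e^{iW}$. Whenever $\theta$ reaches $\varepsilon$ or $2\pi-\varepsilon$, move $V$ so that $\theta$ becomes $2\varepsilon$ or $2\pi-2\varepsilon$, respectively. Each $f_s$ is univalent and $f_s'(0)=8e^{t-s}$. So the state at time $t$ lies in $X$.

Apply any continuous linear functional to $\Phi_S$. By It\^o's formula and \eqref{generator}, the resulting process is a martingale plus the sum of its jumps. By \eqref{diag}, each jump is $O(\varepsilon^2)$.

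To count the jumps, put $b=\max(1,2g-1)$ and $G=\sin^b(\theta/2)$. The drift of $G$ is
\[
\frac{\kappa b}8\Big((b+1-2g)\cot^2\frac\theta2-1\Big)G\ \ge\ -\frac{\kappa b}8 .
\]
We have $0\le G\le1$, and each jump raises $G$ by at least $\delta\varepsilon^b$. Hence the expected number of jumps before time $t$ is $O(\varepsilon^{-b})$. It follows that
\[
\E\,\Phi_S(f_t,x_t,y_t)=\Phi_S(f_0)+O(\varepsilon^{2-b}).
\]
Since $g<3/2$, we have $b<2$. Take for $\nu_t$ a weak limit point, as $\varepsilon\to0$, of the laws of $(f_t,x_t,y_t)$.
\end{proof}

\subsection{The vacuum}

Consider the flat cylinder of circumference $2\pi$ and length $\ell$, without punctures. Give each noncontractible loop the weight $2\cos\vartheta$. By \eqref{opensew}, the amplitude is
\[
\sum_k\frac{\sin(k+1)\vartheta}{\sin\vartheta}\ \tr_{M_k}e^{-2\pi^2(L(0)-c/24)/\ell}.
\]
The character of $M_k$ is the difference of the Verma characters of weights $h_k$ and $h_k+k+1$. Poisson summation therefore gives Cardy's formula \cite{C} for this amplitude:
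\begin{equation}\label{annulus}
\frac{\sqrt{2/g}}{\eta(i\ell/\pi)}\sum_{\rho\in\vartheta/\pi+2\Z}\frac{\sin(\pi\rho/g)}{\sin\vartheta}\,e^{-\ell\rho^2/2g}.
\end{equation}
This is a sum of Verma characters in the variable $e^{-2\ell}$, with weights
\[
\Delta(\rho)=\frac{\rho^2-(1-g)^2}{4g}.
\]

\begin{lemma}\label{shrink}
One can normalize $Z_0$ so that $\Phi_S(8e^tz)\to Z(S)$ as $t\to\infty$, for every disk $S$ with one puncture and a patch.
\end{lemma}
\begin{proof}
If the label $k$ is positive, both sides vanish, because $\pi_k$ kills every multicurve in a disk. So let the puncture carry $u\in M_0$.

The surface $S_f$ is an annulus whose length $\ell$ tends to infinity. Its filled amplitude without punctures is \eqref{annulus} with $\vartheta=\vartheta_0$. On the double, the Ward identities determine insertions of $T$ from this function of $\ell$. They are therefore given by the same combination of traces over Verma modules. The term $\rho=1-g$ has weight $0$ and a nonzero coefficient. All other weights are positive, since $|1-g|<1$. So the normalized correlators of $T$ converge to those of the disk. The uniformizing maps also converge, away from the center of the patch. Hence
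\[
\Phi_S(f;u)/\Phi_S(f;v_0)\longrightarrow Z(S;u)/Z(S;v_0).
\]

By (W2), the logarithmic derivative of $\Phi_S(f;v_0)/Z(S;v_0)$ under a deformation of $S$ outside the patch then tends to zero, locally uniformly. This ratio is Weyl invariant. We may thus assume that the patch is concentric and that $S_f$ is flat. In that case \eqref{weyl} shows that $Z(\hat\C_f)$ is a constant times $e^{c\ell/12}$. The expression \eqref{annulus} is asymptotic to a nonzero multiple of $e^{c\ell/12}$. So the ratio has a nonzero limit independent of $S$, which we absorb into $Z_0$.
\end{proof}

Fix this normalization, and fix a weak limit point $\nu$ of $\nu_t$ as $t\to\infty$.

\begin{thm}\label{vacuum}
For every connected surface $S$ with boundary, and every patch on $S$,
\begin{equation}\label{vac}
Z(S)=\int_X\Phi_S\,d\nu .
\end{equation}
If $S$ is closed and connected, the right side is independent of the patch.
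\end{thm}
\begin{proof}
For a disk with one puncture, combine Proposition \ref{inflate} and Lemma \ref{shrink}. For general $S$ with boundary, cut along an arc that separates off a disk containing the patch and no punctures. The series \eqref{opensew} for $\Phi_S$ converges uniformly on $X$. Integrating it term by term gives the series for $Z(S)$.

Now let $S$ be closed, with two disjoint patches. Make a hole in each and integrate over $X\times X$. By \eqref{vac}, either hole can be integrated out while the other supplies a boundary. So the two patches give the same value. Any two patches are joined by a chain in which consecutive patches are disjoint.
\end{proof}

We define the amplitude of a closed connected surface by \eqref{vac}. It is invariant under isometries and Weyl covariant. It satisfies the Ward identities, because the patch can be moved away from any given point.

\subsection{Interior sewing}

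\begin{defn}
A \emph{cap} is an annulus with one parametrized circle and one ordinary boundary circle. Near the parametrized circle the metric is that of a flat cylinder of circumference $2\pi$. The ordinary circle has a single puncture, which carries a homogeneous vector $u\in M_k$. A family of caps is \emph{bounded} if $\|u\|\le1$ and the geometries lie in a compact family with embedded closed coordinate half-disks and flat collars of a common width.
\end{defn}

\begin{thm}\label{closed}
For every flat cylinder $A$ of circumference $2\pi$ there are a measure space $(\Omega,\lambda)$ and bounded measurable families of caps $e(\omega),e'(\omega)$, with a common label $k(\omega)$, such that $\int C^{k(\omega)}d\lambda<\infty$ for every $C$ and the following holds. If $S$ contains $A$, then
\begin{equation}\label{closedsew}
Z(S)=\int_\Omega\gl Z\big((S\setminus A)\cup e(\omega)\cup e'(\omega)\big)\,d\lambda(\omega).
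\end{equation}
Here $\mathrm{gl}$ joins the two new boundary circles, matching their endpoints.
\end{thm}
\begin{proof}
Apply \eqref{vac} with a patch inside $A$, and fix $(f,x,y)\in X$. In the pair of pants $A_f$, choose two disjoint arcs from the boundary of the hole to itself, one around each end of $A$. Place their four endpoints in a short interval that avoids $x$ and $y$. These arcs cut $A_f$ into two caps and a disk, and $x,y$ lie on one boundary segment of the disk. The same choice works in a neighborhood of $(f,x,y)$. Since $X$ is compact, finitely many choices suffice, on the parts of a Borel partition of $X$.

Apply \eqref{opensew} at both arcs, with orthonormal homogeneous bases on the caps. After $x$ is joined to $y$, the amplitude of the disk is a Temperley--Lieb morphism between $\pi_k$ and $\pi_{k'}$. So it vanishes unless $k=k'$, and is then a scalar multiple of $\pi_k$. Let $m_{kij}(f,x,y)$ be this scalar, multiplied by the sewing and normalization factors. By \eqref{decay} and Proposition \ref{inverse}, $\sum C^k|m_{kij}|$ is bounded on $X$ for every $C$.

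The disk and the filled hole together form an annulus between the two caps, crossed by $k$ parallel strands. This annulus defines $\mathrm{gl}$. Let $\Omega$ be the product of $X$ with the set of indices $(k,i,j)$, put $d\lambda=|m_{kij}|\,d\nu$, and absorb the phase of $m_{kij}$ into one cap.
\end{proof}

Every analytic simple closed curve in the interior has a flat collar after a conformal change of metric. So parts 1--3 of Theorem \ref{A} are proved.

\section{Operator formulation}

\subsection{State spaces}

An \emph{annular module} $W$ consists of finite-dimensional Hilbert spaces $W(k)$, $k\in\N$, on which multicurves in the annulus act compatibly with composition. We require that the full twist act trivially, that $\dim W(k)\le C^{k+1}$, and that $\gamma$ act with norm at most $C^{|\gamma|+1}$.

A graph $\Gamma$ as in Theorem \ref{B}, with eigenvector $\mu$, gives such a module. A basis of $W_\Gamma(k)$ is the set of closed paths of length $k$. Read a path as a labelling by vertices of the intervals between $k$ endpoints on a circle. For a multicurve in any bordism, consider the labellings of its faces that extend the boundary labels and put adjacent vertices on the two sides of each curve. Sum over them with the weight
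\[
\prod_{\text{faces }F}\mu(F)^{\chi(F)}\prod_{\text{outgoing intervals }I}\mu(I)^{-1},
\]
where $\chi$ is the Euler characteristic. A contractible loop contributes $\sum_{v\sim u}\mu(v)/\mu(u)=n$. The weights grow at most exponentially in $|\gamma|$. By additivity of $\chi$, they are compatible with gluing along circles and intervals, and with traces.

A \emph{bordism} is a surface that has, in addition, incoming and outgoing parametrized circles with flat collars. For a general $W$ we consider only annuli. For $W_\Gamma$ we allow all bordisms. Ordinary boundary circles are decorated with vectors or covectors of $W$.

\begin{thm}\label{hilbert}
There are a separable Hilbert space $H_W$ and trace class operators $U(\Sigma):H_W^{\otimes p}\to H_W^{\otimes p'}$, for bordisms $\Sigma$ with $p$ incoming and $p'$ outgoing circles, such that sewing corresponds to composition and partial trace. If $p=p'=0$, then $U(\Sigma)$ is the evaluation of $Z(\Sigma)$.
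\end{thm}
\begin{proof}
An incoming cap $e$ is a cap together with a vector of $W(k)$. An outgoing cap $e'$ carries a covector instead. In bounded families these have norm at most one. Closing all parametrized circles of a bordism by caps and evaluating $Z$ gives a number. By \eqref{decay}, this number is bounded when the caps range over bounded families. In particular we obtain a pairing $\langle e',e\rangle$.

Apply Theorem \ref{closed} to the cylinder $A_m$ of length $1/m$, and insert an orthonormal basis of $W(k)$. This gives finite measures $\lambda_m$ and bounded families such that, inside any amplitude,
\begin{equation}\label{resolution}
A_m=\int|e_m(\omega)\rangle\langle e'_m(\omega)|\,d\lambda_m(\omega).
\end{equation}
Put $B_{m,j}=\sup|\langle e'_m(\omega),e_j(\omega')\rangle|$. Choose $\varepsilon_m>0$ such that $\varepsilon_m\lambda_m(\Omega_m)B_{m,j}^2\le2^{-m}$ for $j\le m$. On the span of the incoming caps, define
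\[
\|x\|^2=\sum_m\varepsilon_m\int|\langle e'_m(\omega),x\rangle|^2\,d\lambda_m(\omega).
\]

A bounded family of incoming caps has a common collar containing some $A_j$. So \eqref{resolution} gives $|\langle e'_m(\omega),e\rangle|\le CB_{m,j}$, and the family is bounded in this seminorm. Similarly, \eqref{resolution} and the Cauchy--Schwarz inequality show that a bounded family of outgoing caps gives uniformly bounded functionals. Let $H_W$ be the Hausdorff completion. It is a subspace of a separable $L^2$ space. The incoming caps span a dense subspace, and the outgoing caps separate points.

Given $\Sigma$, remove a copy of $A_m$ from every collar and replace it by \eqref{resolution}. This gives an integral, against a finite measure, of a bounded family of rank one operators. The integral is a trace class operator $U(\Sigma)$. Its matrix elements between caps are the amplitudes of the capped surfaces, and these determine it. The matrix elements of a composition or partial trace are again integrals of the form \eqref{closedsew}. They therefore equal those of the sewn bordism.
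\end{proof}

Let $U(q)$, $0<|q|<1$, be the operator of the flat cylinder with length $-\log|q|$ and twist $\arg q$. These operators form a commutative semigroup. Let $H_W^{\rm fin}$ be the sum of their generalized eigenspaces with nonzero eigenvalue. Each of these spaces is finite-dimensional, and on them
\[
U(q)=q^{L(0)-c/24}\,\bar q^{\bar L(0)-c/24},\qquad e^{2\pi i(L(0)-\bar L(0))}=1 .
\]
By Lidskii's theorem, $\tr\,U(q)$ is the character of $H_W^{\rm fin}$.

The construction of $U$ also applies with stress tensors inserted. Their modes give bounded operators $L(m)U(q)$ and $\bar L(m)U(q)$, which shift the weights by Cauchy's theorem. By (W1), $H_W^{\rm fin}$ is thus a module for two commuting Virasoro algebras, and its vectors obey the Ward identities of bulk fields.

\subsection{The torus and the bulk fields}

Let $W_w$ be the module spanned by planar pairings in a punctured disk, in which a loop around the puncture has weight $w=2\cos\vartheta$. For all but countably many $w$, its Gram forms are nondegenerate \cite{GL}. In that case, for $m>0$, no nonzero vector of $W_w(m)$ is killed by all contractions of cyclically adjacent endpoints.

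\begin{lemma}\label{sector}
For all but countably many real $\vartheta$, the module $H_{W_w}^{\rm fin}$ is the direct sum, over $\rho\in\vartheta/\pi+2\Z$, of one Verma module of weights $(\Delta(\rho),\Delta(\rho))$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the space of vectors in one generalized eigenspace that are killed by all positive modes. For $x\in\mathcal P$, let $F_m(x)\in W_w(m)$ be the amplitude of the disk with $x$ at the center and $m$ insertions of $\psi$ on the boundary.

We claim that a subspace of $\mathcal P$ that is invariant under $L(0),\bar L(0)$ and killed by $F_0$ is zero. Contracting two adjacent endpoints of $F_m$ selects the channel $M_0$. By the Ward identities, the result is expressed through $F_{m-2}$ on the same subspace. So every $F_m$ vanishes on the subspace, by induction and nondegeneracy. Fusing the insertions and applying Virasoro modes, we see that the amplitude with any $u\in M_k$ vanishes. By (W2), a change of coordinate at the center acts on $\mathcal P$ only through $L(0)$ and $\bar L(0)$. Thus all outgoing caps vanish on the subspace, which proves the claim.

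It follows that a polynomial in $L(0),\bar L(0)$ vanishes on $\mathcal P$ as soon as its composition with $F_0$ does. Rotation invariance of $F_0$ gives $L(0)=\bar L(0)$ on $\mathcal P$.

Put $G(\theta)=(2\sin(\theta/2))^{2h_1}F_2$, where $\theta$ is the angle between the insertions. As in Lemma \ref{pde},
\[
G''+(1-g)\cot(\theta/2)\,G'+g\,G\,L(0)=0 .
\]
The exponents at $\theta=0$ are $0$ and $2g-1$. Writing $L(0)=\Delta(\rho)$, the regular solution is
\[
\varphi(\theta)={}_2F_1\big(1-g-\rho,\,1-g+\rho;\,\tfrac32-g;\,\sin^2(\theta/4)\big),
\]
which is entire in $L(0)$. The two contractions of $G$ are $\varphi(\theta)F_0$ and $\varphi(2\pi-\theta)F_0$.

The regular part of $G$ at $\theta=0$ is $n^{-1}\varphi(\theta)$ times the short arc applied to $F_0$. Contracting this on the other side creates a loop around the puncture, and gives $(w/n)\varphi(\theta)F_0$. On the other hand, by Gauss's formula the regular part of $\varphi(2\pi-\theta)$ is $(2\cos\pi\rho/n)\varphi(\theta)$. Hence $2\cos\pi\rho=w$ on $\mathcal P$. As an equation for $L(0)$, this has simple roots for generic $\vartheta$. So $L(0)$ is a scalar $\Delta(\rho)$ with $\rho\in\vartheta/\pi+2\Z$, and the claim gives $\dim\mathcal P\le1$.

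For generic $\vartheta$, the numbers $\Delta(\rho)$ are distinct modulo $\frac12\Z$, and none differs from a Kac weight by an integer. Then $H_{W_w}^{\rm fin}$ is a direct sum of irreducible Verma modules, with at most one for each $\rho$.

Finally, up to a shift of $\ell$, the function \eqref{annulus} is a matrix element of $U(e^{-\ell})$. Since this operator is compact, every exponent in the expansion as $\ell\to\infty$ comes from $H_{W_w}^{\rm fin}$. All coefficients in \eqref{annulus} are nonzero for generic $\vartheta$. So each $\rho$ occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}, part 4]
For $a\in\Z+\tau\Z$, let $Z_a$ be the sum of $Z_\gamma$ over all oriented multicurves of homology class $a$.

Consider the module of oriented strands with total flux zero. In it, a strand has weight $e^{i\vartheta_0/2\pi}$ per unit of turning angle, and weight $e^{\pm i\vartheta}$ for each crossing of a seam. Summing over orientations maps $W_w$ to this module. By nondegeneracy the map is injective, and both modules have dimension $\binom m{m/2}$ in degree $m$. So they are isomorphic. Noncontractible loops on a flat torus have zero turning. Hence, with $q=e^{2\pi i\tau}$, Theorem \ref{closed} and Lemma \ref{sector} give
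\[
\sum_{m\in\Z}Z_me^{im\vartheta}=\tr_{H_{W_w}}U(q)=|\eta(\tau)|^{-2}\sum_{\rho\in\vartheta/\pi+2\Z}e^{-\pi y\rho^2/g}.
\]
Poisson summation yields, for $a\in\Z$,
\begin{equation}\label{Za}
Z_a=\frac{\sqrt{g/y}}{2|\eta(\tau)|^2}\,e^{-\pi g|a|^2/4y}.
\end{equation}
Both sides are unchanged by rescaling the lattice or changing its basis. So \eqref{Za} holds for all $a$. The components of a multicurve on the torus are parallel, so expanding $(e^{i\vartheta}+e^{-i\vartheta})^{\#\gamma}$ over orientations gives \eqref{torus}.
\end{proof}

Let $r\in\frac12\Z$ with $r>0$, and let $rs\in\Z$. Let $W_{(r,s)}$ be the standard module with $2r$ strands ending at the puncture \cite{GL}. In it, contracting two of these strands gives zero, and rotating them by one step gives $e^{i\pi s}$.

\begin{cor}\label{fields}
$H_{W_{(r,s)}}$ contains a primary vector $V_{(r,s)}$ of weights $(h_{r,s},h_{r,-s})$, unique up to scale. Let $\Sigma$ have any genus and $N$ incoming circles. Let $\phi$ be a function of exponential growth on multicurves in $\Sigma$ that obeys the relations of $W_{(r_i,s_i)}$ at the $i$-th circle. Then $\phi\circ Z$ extends from caps to a bounded multilinear form on the spaces $H_{W_{(r_i,s_i)}}$. It thus defines a correlation function $\langle V_{(r_1,s_1)}\cdots V_{(r_N,s_N)}\rangle_\phi$.
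\end{cor}
\begin{proof}
For generic twist, the standard module is isomorphic to the module of oriented strands of flux $2r$, by the argument just given. Their traces therefore agree for every twist. By \eqref{Za} and Poisson summation,
\[
\tr\,U(q)=\sum_me^{i\pi sm}Z_{m+2r\tau}
=|\eta(\tau)|^{-2}\sum_{s'\in s+2\Z}q^{(gr-s')^2/4g}\,\bar q^{(gr+s')^2/4g}.
\]
Since $g$ is irrational, only the terms $s'=\pm s$ have weights congruent to $(h_{r,s},h_{r,-s})$ modulo $\Z^2$. For $s\ne0$, their lowest weights differ by $(rs,-rs)$. So the required weight space is one-dimensional and is killed by all positive modes. Boundedness follows by inserting \eqref{resolution} in each collar.
\end{proof}

The combinatorial maps of \cite{GJNRS} give functions $\phi$ of this kind that are invariant under the mapping class group. The corresponding correlation functions are single-valued.

\subsection{Height models}

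\begin{proof}[Proof of Theorem \ref{B}]
The number $e^{i\pi g}$ is algebraic and is not a root of unity. So Assumption \ref{ass} holds by Baker's theorem, and $g$ is transcendental by the Gelfond--Schneider theorem \cite{B}. Hence $c$ is transcendental.

Theorem \ref{hilbert} for $W_\Gamma$ gives the operators and interior sewing. Boundary sewing is \eqref{opensew} combined with the state sum. The open state space between vertices $u$ and $v$ is $\bigoplus_kM_k\otimes E_k(u,v)$, where $E_k(u,v)$ is the image of $\pi_k$ on paths of length $k$ from $u$ to $v$. On the torus, the state sum of $j$ parallel loops is the trace of the $j$-th power of the adjacency matrix. This gives the partition function.

It remains to determine the space $\mathcal V=\ker\bar L(-1)\subset H_{W_\Gamma}^{\rm fin}$ of holomorphic fields. Since $[\bar L(m+1),\bar L(-1)]=(m+2)\bar L(m)$, descending induction shows that $\bar L(m)\mathcal V=0$ for all $m\ge-1$. So $L(0)$ has integer eigenvalues on $\mathcal V$.

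Insert $x\in\mathcal V$ in a disk and $u\in M_k$ on its boundary. The stress tensor is regular at the mirror point, so the amplitude is an invariant pairing of $\mathcal V$ with $M_k$. It vanishes for $k>0$, because $h_k$ is irrational. Outgoing caps separate points, so $\mathcal V$ embeds in $M_0^*\otimes W_\Gamma(0)$. Since $M_0$ is simple, $\mathcal V$ is a direct sum of copies of $M_0$.

Let $x\in\mathcal V$ have weight zero, and write its disk amplitude as $F_0(x)=\sum_vb(v)v$. The amplitude $F_2(x)$ has only the channel $M_0$, on whichever side the two insertions are fused. For boundary intervals labelled by adjacent vertices $u$ and $v$, the two expansions give $b(u)/\mu(u)=b(v)/\mu(v)$. As $\Gamma$ is connected, there is at most one copy of $M_0$. The vector of a disk with one outgoing circle supplies this copy. It is nonzero because the disk partition function is nonzero.
\end{proof}

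\begin{rema}
The hypothesis of Theorem \ref{B} holds whenever $\Gamma$ has spectral radius greater than $2$ and $n\in(-2,2)$ is a Galois conjugate of that radius. One takes the conjugate of the Perron--Frobenius eigenvector. For example, let $\Gamma$ be a triangle with one pendant edge, and let $n\approx0.311$ be the middle root of $x^3-x^2-3x+1$. This gives one theory with $c\approx-1.213$ and another with $c\approx0.161$.
\end{rema}

\end{document}
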